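\documentclass[a4paper,10pt]{article}
\usepackage{latexsym,amsthm,amsfonts,amsmath}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\def \H{{\mathbb H}}
\def \R{{\mathbb R}}
\def \Z{{\mathbb Z}}
\def \T{{\mathcal T}}

\begin{document}

\begin{center}
{\huge Compact right-angled hyperbolic\\[4pt] 4-polytopes are glued from 120-cells}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{15pt}

\begin{center}
\parbox{11.5cm}{
\small
{\it Abstract.}
We prove that every compact right-angled polytope in four-dimensional hyperbolic space is a union of cells
of the regular tessellation by 120-cells. Together with known results in the other dimensions, this completes the
classification of compact right-angled hyperbolic polytopes. In particular, all cocompact right-angled reflection
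groups in $\H^4$ are arithmetic and commensurable, and the 120-cell is the only polytope of this class with
the least number of facets, and the only one of least volume.
}
\end{center}

\vspace{15pt}

\section{Introduction}

This paper concerns the classification of compact Coxeter polytopes in the hyperbolic space $\H^d$.
They exist only for $d<30$~\cite{abs}, and they are classified for $d\le 3$ by theorems of Poincar\'e and
Andreev~\cite{Andr}. For $d\ge 4$ classifications have been obtained under combinatorial restrictions.
One may bound the number of facets, as in~\cite{Lan},~\cite{K},~\cite{Ess} and~\cite{d+3}. One may also bound the number
of pairs of non-intersecting facets, that is, of dotted edges in the Coxeter diagram. Felikson and Tumarkin
classified the polytopes with no such pair~\cite{nodots} and with exactly one~\cite{onedot}. In~\cite{essential} they
proposed to reduce the general problem to a list of minimal polytopes, from which all the others are obtained by
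gluing and by passing to reflection subgroups.

We treat the class at the opposite end from that of~\cite{nodots} and~\cite{onedot}, where \emph{all} edges of the
diagram are dotted. These are the right-angled polytopes. In dimension $2$ they are the right-angled polygons with at
least five sides. In dimension $3$ they are described by Pogorelov~\cite{Pog} and Andreev~\cite{Andr}. In dimensions $d\ge 5$
there are none (see Potyagailo and Vinberg~\cite{PV}). The remaining case is $d=4$.

The basic example in $\H^4$ is the regular right-angled 120-cell. Its reflected copies form a regular
tessellation~\cite{Cox}, and every convex finite union of cells of this tessellation is again right-angled.
These polytopes are a standard source of closed hyperbolic 4-manifolds (see~\cite{M}). As far as we know, it has been open
whether there are any others. Potyagailo and Vinberg~\cite{PV} asked, in particular, whether $120$ is the least possible
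number of facets. Kolpakov proved the analogous minimality of the 24-cell among ideal right-angled
4-polytopes~\cite{Kol}, and recently found the sharp dimension bounds for ideal and for finite volume right-angled
polytopes~\cite{Kol2}. We prove the following theorem.

\bigskip
\noindent
{\bf Main Theorem.}
{\it Every compact right-angled polytope in $\H^4$ is a union of cells of a regular tessellation of $\H^4$ by
right-angled 120-cells.}

\bigskip

The theorem yields a combinatorial description of the class. If two compact right-angled 4-polytopes have
combinatorially equivalent facets, then these facets are isometric~\cite{Andr}. Placing the polytopes on opposite
sides of this common facet, we get a new right-angled polytope. We call this operation {\it gluing}.

\begin{cor}
\label{glue}
The compact right-angled polytopes in $\H^4$ are exactly the polytopes obtained from copies of the 120-cell
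by finitely many gluings.
\end{cor}

\begin{cor}
\label{min}
Let $P\subset\H^4$ be a compact right-angled polytope.

1) $P$ has at least $120$ facets, with equality for the 120-cell only.

2) The volume of $P$ is $\frac{34}{3}\pi^2k$ for a positive integer $k$. Every $k$ occurs, and $k=1$ for the 120-cell only.

3) The reflection group of $P$ is a finite index subgroup of the reflection group of a 120-cell. In particular,
it is arithmetic, and all these groups are commensurable up to conjugacy.
\end{cor}

\begin{cor}
\label{euler}
If a closed hyperbolic 4-manifold is tessellated by compact right-angled polytopes, then its Euler characteristic
is divisible by $17$.
\end{cor}

Right angles are essential here: compact Coxeter 4-polytopes in general fall into infinitely many
commensurability classes~\cite{BDR}.

The proof goes as follows. Call an edge {\it bad} if its length is not a multiple of the edge length of the 120-cell.
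Among the facets containing bad edges we take the one farthest from a fixed interior point. Inside this facet, all
2-faces containing bad edges are close to one point. This forces each of them to be a pentagon, once a part tiled by
regular pentagons is cut off. Comparing the sides of these pentagons with the side of the regular one, we obtain a
distribution of signs which contradicts Cauchy's combinatorial lemma. The choice of a face farthest from an interior point is
taken from Nikulin's method of narrow parts~\cite{N} (see also~\cite{Bog}). The count of sign changes is taken from Cauchy's proof of
the rigidity of convex polyhedra. What is new is to apply the first to bad facets only, and the second to edge lengths reduced
modulo the edge of the 120-cell.

Section~\ref{tool} collects the tools. In Section~\ref{proof} we treat dimensions $2$, $3$ and $4$ in this order,
each step using the previous one, and then deduce the corollaries. The Appendix lists the few values of cosines
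used in the proof. No computer search is involved.

\section{Technical tools}
\label{tool}

We refer to~\cite{refl} for general facts on acute-angled polytopes.

\subsection{Notation}

All polytopes are compact and convex. We use the hyperboloid model $\H^d\subset\R^{d,1}$, and denote by $e_f$ the outer unit
normal of a facet $f$. A right-angled polytope is simple, and its faces are right-angled. The hyperplanes of two
non-adjacent facets are disjoint.

For a point $x$ and a facet $f$ we put
$$h(x,f)=(x,e_f)^2 .$$
Thus $h(x,f)=\sinh^2\rho$, where $\rho$ is the distance from $x$ to the hyperplane of $f$.

If $\ell_1,\dots,\ell_5$ are the consecutive side lengths of a right-angled pentagon, then
\begin{equation}
\label{pent}
\cosh \ell_i=\coth \ell_{i-1}\,\coth \ell_{i+1}
\end{equation}
(see~\cite[Theorem~2.3.4]{Bus}). We denote by $\delta$ the side length of the regular right-angled pentagon, and put
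$\varphi=(1+\sqrt5)/2$. By~(\ref{pent}),
$$\cosh\delta=\sinh^2\delta=\coth^2\delta=\varphi .$$
The 2-faces of the right-angled 120-cell are regular pentagons, so its edges have length $\delta$ too.

An edge of a right-angled polytope is called {\it good} if its length lies in $\delta\Z$, and {\it bad} otherwise.
A face is called {\it bad} if it contains a bad edge.

\subsection{Tessellations}

Let $d=2$ or $d=4$. By a {\it tessellation} we mean a regular tessellation of $\H^d$ by right-angled pentagons or by
right-angled 120-cells, respectively. Its {\it walls} are the hyperplanes containing facets of cells. Any two walls are
orthogonal or disjoint, and exactly $d$ walls pass through each vertex. The intersection of $d-1$ mutually orthogonal walls
is a line, which the walls orthogonal to it divide into edges of length $\delta$.

The tessellation is regular, so every isometry permuting the $d$ walls through a vertex preserves it. Hence
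any $d$ mutually orthogonal hyperplanes through a point are walls of a unique tessellation. For a vertex $v$ of a
right-angled $d$-polytope, we denote by $\T_v$ the tessellation defined in this way by the $d$ facets containing $v$.

\begin{lemma}
\label{same}
Let $v$ and $w$ be the ends of an edge of a right-angled $d$-polytope, $d=2$ or $4$. Then $\T_v=\T_w$ if and only if the edge is good.
\end{lemma}

\begin{proof}
The $d-1$ facets containing the edge lie in walls of both tessellations. The remaining facet through $w$ is orthogonal to the
edge. It lies in a wall of $\T_v$ if and only if the distance from $v$ to $w$ belongs to $\delta\Z$.
\end{proof}

\begin{lemma}
\label{near}
Let $p$ be a cell of a tessellation of $\H^2$.

1) A wall at distance less than $\delta$ from $p$ contains a side of $p$.

2) The lines of two distinct sides of $p$ are orthogonal or lie at distance $\delta$. These two lines determine the tessellation.
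\end{lemma}

\begin{proof}
Two non-adjacent sides of $p$ are joined by a third side, which is their common perpendicular. So the tessellation has a vertex at
the intersection point of the two lines or at the foot of their common perpendicular. This proves the second statement.

The cells with a side on a wall $m$ form a strip. The sides bounding the strip lie on lines at distance $\delta$ from $m$, and
the only walls entering its interior are $m$ and the walls orthogonal to $m$. Therefore, disjoint walls lie at distance
at least $\delta$.

Now let $m$ be a wall containing no side of $p$. Then $m$ is disjoint from $p$. Let $y\in m$ and $z\in p$ be the closest points.
If $z$ is interior to a side, then $yz$ is the common perpendicular of two walls, so its length is at least $\delta$.
If $z$ is a vertex, then $y$ lies in the closed quadrant at $z$ opposite to $p$. The wall $m$ cannot be orthogonal to both walls
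through $z$, so it is disjoint from one of them. This wall separates $m$ from $p$, and again the distance is at least $\delta$.
\end{proof}

\subsection{Distances and angles}

For a point $x$ and a face $f$, we denote by $x_f$ the orthogonal projection of $x$ to the subspace spanned by $f$.

\begin{lemma}
\label{proj}
Let $x$ be an interior point of a right-angled polytope, and let $f$ be a facet. Then $x_f$ is an interior point of $f$, and
for every facet $g$ adjacent to $f$
$$h(x_f,f\cap g)=\frac{h(x,g)}{1+h(x,f)},$$
where $f\cap g$ is regarded as a facet of $f$.
\end{lemma}

\begin{proof}
We have $x_f=\bigl(x-(x,e_f)e_f\bigr)/\sqrt{1+h(x,f)}$. Since $(e_f,e_g)=0$, the outer unit normal of $f\cap g$ in $f$ is $e_g$, and
$(x_f,e_g)=(x,e_g)/\sqrt{1+h(x,f)}<0$.
\end{proof}

By induction, the projection of $x$ to any face is an interior point of that face. Next, we put
$$A(a,b)=\arccos\frac{\sqrt{ab}}{\sqrt{(1+a)(1+b)}},\qquad
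B(a,b)=\arccos\frac{\sqrt{ab}-\varphi}{\sqrt{(1+a)(1+b)}} .$$

\begin{lemma}
\label{angle}
Let $s$ and $s'$ be sides of a convex polygon, and let $x$ be an interior point with $h(x,s)\le a$ and $h(x,s')\le b$.
Let $\psi$ be either of the two angles at $x$ between the perpendiculars dropped to $s$ and $s'$.

1) If $(e_s,e_{s'})=0$, then $\psi\ge A(a,b)$. The smaller of the two angles is acute.

2) If $(e_s,e_{s'})=-\varphi$, then $\psi\ge B(a,b)$.
\end{lemma}

\begin{proof}
Let $\rho$ and $\rho'$ be the distances from $x$ to the two lines. Then $e_s=x\sinh\rho+u\cosh\rho$, where $u$ is the unit tangent
vector at $x$ directed along the perpendicular, and similarly for $s'$. Hence
$$\cos\psi=\tanh\rho\,\tanh\rho'+\frac{(e_s,e_{s'})}{\cosh\rho\,\cosh\rho'} .$$
For $(e_s,e_{s'})\le 0$ the right-hand side is increasing in $\rho$ and in $\rho'$.
\end{proof}

\subsection{Signs of edges}

Let $x$ be an interior point of a right-angled polytope. Its projection to an edge $e$ divides $e$ into two segments.
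Denote their lengths by $l'$ and $l''$. We call $x$ {\it generic} if, for every edge, neither $l'$ nor $l''$ lies in $\delta\Z$.
The non-generic points lie in finitely many hyperplanes.

Let $x$ be generic, and denote by $r(l)\in(0,\delta)$ the remainder of $l\notin\delta\Z$ modulo $\delta$.
The {\it reduced length} of $e$ is
$$\lambda(e)=r(l')+r(l'') .$$
It is congruent to the length of $e$ modulo $\delta$, so $\lambda(e)\ne\delta$ if $e$ is bad. The {\it sign} of a bad edge
is the sign of $\lambda(e)-\delta$.

If $e$ lies in a face $f$, then $x$ and $x_f$ have the same projection to $e$. So $x_f$ is a generic point of $f$, and it
defines the same reduced lengths and signs on the edges of $f$ as $x$ does.

We will use the following classical lemma of Cauchy (see e.g.~\cite{AZ}, the chapter ``Three applications of Euler's formula'').

\begin{lemma}
\label{cauchy}
Let $G$ be a non-empty finite graph without loops and multiple edges, embedded in the sphere. Let a sign be assigned
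to each edge. Then $G$ has a vertex around which the signs change at most twice.
\end{lemma}

\section{Proof of the Main Theorem}
\label{proof}

We first describe the polygons whose bad sides are close to a point. Then we show that the bad faces of a 3-polytope cannot all
be close to a point. Finally, we find a 3-polytope of this forbidden kind in any 4-polytope with a bad edge.

\subsection{Dimension 2}

Let $Q$ be a right-angled polygon with at least one bad side, and let $x$ be a generic point of $Q$. Denote by
$s_1,\dots,s_k$ the bad sides in cyclic order, with indices taken modulo $k$. Let $y_i$ be the projection of $x$ to $s_i$.
Let $\psi_i$ be the angle swept at $x$ by a point moving along the boundary of $Q$ from $y_i$ to $y_{i+1}$. Then
\begin{equation}
\label{sum}
\psi_1+\dots+\psi_k=360^\circ .
\end{equation}
We call $(s_i,s_{i+1})$ an {\it orthogonal pair} if the lines of these sides are orthogonal, and a {\it $\delta$-pair} if they lie at
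distance $\delta$. The inner product of the outer normals is $0$ in the first case and $-\varphi$ in the second.

\begin{lemma}
\label{polygon}
Suppose that $h(x,s_i)\le 0.745$ for all $i$. Then

1) either $k=5$ and all five pairs $(s_i,s_{i+1})$ are orthogonal, or $k=4$, three of the pairs are orthogonal and the
fourth is a $\delta$-pair;

2) the signs of $s_1,\dots,s_k$ change at least four times around $Q$.
\end{lemma}

\begin{proof}
The vertices of $Q$ between $s_i$ and $s_{i+1}$ are connected by good sides. By Lemma~\ref{same}, they define one and the
same tessellation, which we denote by $\T_i$. The lines of $s_i$ and $s_{i+1}$ are walls of $\T_i$. Since $s_i$ is bad,
\begin{equation}
\label{differ}
\T_{i-1}\ne\T_i\quad\text{for all }i .
\end{equation}
In particular, $k\ge 2$.

Let $p_i$ be a cell of $\T_i$ containing $x$. As $0.745<\sinh^2\delta$, Lemma~\ref{near} shows that the lines of $s_i$ and
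$s_{i+1}$ contain sides of $p_i$. Hence $(s_i,s_{i+1})$ is an orthogonal pair or a $\delta$-pair, and these two lines determine $\T_i$.
By Lemma~\ref{angle},
\begin{equation}
\label{rough}
\begin{array}{ll}
\psi_i\ge A(0.745,0.745)>64^\circ&\text{for an orthogonal pair,}\\[3pt]
\psi_i\ge B(0.745,0.745)>120^\circ&\text{for a $\delta$-pair.}
\end{array}
\end{equation}
So by~(\ref{sum}) there are at most two $\delta$-pairs.

\medskip
\noindent
{\bf The number of bad sides.}
If $k=2$, then $\T_1$ and $\T_2$ are determined by the same two lines, contrary to~(\ref{differ}).

Let $k=3$. There are no three mutually orthogonal lines in $\H^2$, and there are at most two $\delta$-pairs. So the
off-diagonal entries of the Gram matrix of the three normals are $0,0,-\varphi$ or $0,-\varphi,-\varphi$.
Both matrices are non-degenerate, and both occur for triples of sides of the regular pentagon: the first for three consecutive sides,
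the second for two adjacent sides and the side opposite to their common vertex. Hence the three lines contain sides of one
regular right-angled pentagon. By Lemma~\ref{near}, its tessellation coincides with each $\T_i$, contrary to~(\ref{differ}).

Thus $k\ge 4$. We compare~(\ref{sum}) with~(\ref{rough}). Two $\delta$-pairs are impossible, since $2\cdot120+2\cdot64>360$.
If there is one $\delta$-pair, then $k=4$, since $120+4\cdot 64>360$. If there is none, then $k\le 5$, since $6\cdot 64>360$, and $k\ne4$,
since there is no right-angled quadrilateral. This proves the first statement.

\medskip
\noindent
{\bf An auxiliary pentagon.}
By~(\ref{sum}) and~(\ref{rough}), every $\psi_i$ is less than $360^\circ-3\cdot64^\circ<180^\circ$. So $\psi_i$ is the smaller of the two
angles between the rays $xy_i$ and $xy_{i+1}$. Let $L_i$ be the part of $p_i$ inside this angle. Notice that $y_i$ and $y_{i+1}$ lie on sides of $p_i$.

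For an orthogonal pair, $L_i$ is the quadrilateral with vertices $x$, $y_i$, $y_{i+1}$ and the common point of the two lines.
For a $\delta$-pair, let $c$ be the side of $p_i$ joining the two lines. By Lemma~\ref{angle}, the perpendicular from $x$ to $c$ makes an
acute angle with each of the rays $xy_i$ and $xy_{i+1}$, so it lies inside the angle $\psi_i$. Hence $L_i$ is bounded by the segments
$xy_i$ and $xy_{i+1}$, by parts of the two lines, and by the whole side $c$.

It follows that $\Pi=L_1\cup\dots\cup L_k$ is a right-angled pentagon. It has one side on the line of each $s_i$. If $k=4$,
its fifth side is $c$, of length $\delta$.

We claim that the side of $\Pi$ on the line of $s_i$ has length $\lambda(s_i)$. The point $y_i$ divides this side into two parts,
one in $L_{i-1}$ and one in $L_i$. The part in $L_i$ is contained in a side of $p_i$ and ends at a vertex $z$ of $p_i$. Let $v$ be the
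end of $s_i$ lying inside the angle $\psi_i$. Both $z$ and $v$ are vertices of $\T_i$, and they lie on the line of $s_i$ on the same side of $y_i$.
So $|y_iz|$ is at most $\delta$ and is congruent to $|y_iv|$ modulo $\delta$. Since $x$ is generic, $|y_iz|=r(|y_iv|)$.
The part in $L_{i-1}$ is treated in the same way, which proves the claim.

\medskip
\noindent
{\bf Sign changes.}
Suppose that the signs of $s_1,\dots,s_k$ change at most twice. If $k=4$, give $c$ the sign of one of its neighbors. This does not
alter the number of changes. Now three consecutive sides of $\Pi$ have the same sign. Denote their lengths by $\ell_1,\ell_2,\ell_3$.

If the sign is positive, then $\ell_1,\ell_2,\ell_3\ge\delta$, with at most one equality. By~(\ref{pent}),
$$\cosh\ell_2=\coth\ell_1\,\coth\ell_3<\coth^2\delta=\cosh\delta ,$$
a contradiction. If the sign is negative, the same argument works with all inequalities reversed. The number of sign changes is even,
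so it is at least four.
\end{proof}

\subsection{Dimension 3}

Let $F$ be a right-angled 3-polytope, and let $x$ be a generic point of $F$. For a 2-face $g$ we write $t_g=h(x,g)$.
Throughout this subsection we assume that
$$t_g<1\quad\text{for every bad 2-face }g. \eqno(*)$$
A bad side of a 2-face $g$ has the form $g\cap s$, where $s$ is another bad 2-face. By Lemma~\ref{proj},
\begin{equation}
\label{side}
h(x_g,g\cap s)=\frac{t_s}{1+t_g} .
\end{equation}

\begin{lemma}
\label{apply}
For every bad 2-face $g$, the polygon $g$ and the point $x_g$ satisfy the assumption of Lemma~\ref{polygon}.
\end{lemma}

\begin{proof}
Suppose not. By~(\ref{side}), there is a bad edge $g\cap s$ with
$$t_s>0.745\,(1+t_g) .$$
In particular, $0.745<t_s<1$. We will obtain a contradiction in the polygon $s$.

Choose a row of Table~\ref{bounds} whose interval contains $t_s$, and take $a$ and $b$ from this row.
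By~(\ref{side}) and~$(*)$, every bad side $s\cap g'$ of $s$ satisfies
$$h(x_s,s\cap g')<\frac{1}{1+t_s}\le b .$$
For the side $s\cap g$ we also have
$$h(x_s,s\cap g)=\frac{t_g}{1+t_s}<\frac{t_s/0.745-1}{1+t_s}\le a .$$
To check the inequalities involving $b$ and $a$, it is enough to substitute the left and the right end of the interval,
respectively, since the first function of $t_s$ decreases and the second increases.

\begin{table}[!h]
\begin{center}
\caption{Lower bounds for angles, in degrees. The last column bounds $2A(a,b)+A(b,b)+B(b,b)$.}
\label{bounds}
\vspace{10pt}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$t_s$ & $a$ & $b$ & $A(a,b)$ & $A(b,b)$ & $B(b,b)$ & sum\\
\hline
$[0.745,\,0.82]$ & $0.056$ & $0.574$ & $82.0$ & $68.6$ & $131.5$ & $364.1$\\
$[0.82,\,0.89]$ & $0.103$ & $0.550$ & $79.5$ & $69.2$ & $133.5$ & $361.7$\\
$[0.89,\,0.95]$ & $0.142$ & $0.530$ & $78.0$ & $69.7$ & $135.3$ & $361.0$\\
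$[0.95,\,1]$ & $0.172$ & $0.513$ & $77.1$ & $70.1$ & $136.9$ & $361.2$\\
\hline
\end{tabular}
\end{center}
\end{table}

Since $b<0.745$, Lemma~\ref{polygon} applies to $s$ and $x_s$. There are three cases. In each of them we estimate the sum
of the angles $\psi_i$ at $x_s$ by Lemma~\ref{angle}.

\medskip
\noindent
{\bf Case (1):} $s$ has five bad sides.\\
The sum is at least $2A(a,b)+3A(b,b)$. In the four rows of the table this exceeds
$369^\circ$, $366^\circ$, $365^\circ$ and $364^\circ$, respectively.

\medskip
\noindent
{\bf Case (2):} $s$ has four bad sides, and $s\cap g$ does not belong to the $\delta$-pair.\\
The sum is at least $2A(a,b)+A(b,b)+B(b,b)$. By the last column of the table, this exceeds $360^\circ$.

\medskip
\noindent
{\bf Case (3):} $s$ has four bad sides, and $s\cap g$ belongs to the $\delta$-pair.\\
In all rows $a\le0.172$ and $b\le0.574$. So the angle of the $\delta$-pair is at least $B(0.172,0.574)>163^\circ$.
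The other three angles add up to at least $A(a,b)+2A(b,b)>214^\circ$. The sum exceeds $377^\circ$.

\medskip
Each case contradicts~(\ref{sum}).
\end{proof}

\begin{lemma}
\label{d3}
Under the assumption $(*)$, the polytope $F$ has no bad edges.
\end{lemma}

\begin{proof}
Suppose that $F$ has a bad edge. Consider the subgraph of the dual graph of $F$ whose vertices are the bad 2-faces and whose edges are the
bad edges. It is non-empty, it is embedded in the sphere, and it has neither loops nor multiple edges. Give each of its edges the sign
defined by $x$. The cyclic order of the edges at a vertex $g$ is the cyclic order of the bad sides of the polygon $g$, and their signs are
those defined by $x_g$. By Lemmas~\ref{apply} and~\ref{polygon}, the signs change at least four times around every vertex.
This contradicts Lemma~\ref{cauchy}.
\end{proof}

\subsection{Dimension 4}

Let $P$ be a compact right-angled polytope in $\H^4$.

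\begin{lemma}
\label{d4}
All edges of $P$ are good.
\end{lemma}

\begin{proof}
Suppose that $P$ has a bad edge. Fix a generic point $o$ of $P$, and choose a bad facet $F$ for which $h(o,F)$ is the largest.
The point $x=o_F$ is a generic point of $F$.

Let $g$ be a bad 2-face of $F$. Then $g=F\cap G$ for a facet $G$ of $P$. This facet contains a bad edge, so $h(o,G)\le h(o,F)$.
By Lemma~\ref{proj},
$$h(x,g)=\frac{h(o,G)}{1+h(o,F)}\le\frac{h(o,F)}{1+h(o,F)}<1 .$$
Thus $F$ and $x$ satisfy $(*)$. By Lemma~\ref{d3}, $F$ has no bad edges, contrary to its choice.
\end{proof}

The edge graph of $P$ is connected. By Lemmas~\ref{d4} and~\ref{same}, all vertices $v$ of $P$ define the same tessellation $\T_v$.
So every facet of $P$ lies in a wall of this tessellation, and $P$ is a union of its cells. This proves the Main Theorem.

\begin{remark}
The fourth dimension is used only to produce a 3-polytope satisfying $(*)$. In $\H^3$ the same choice produces a single polygon,
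and there is no graph to which Lemma~\ref{cauchy} could be applied. Indeed, there are right-angled 3-polytopes with $14$ faces, and
none of them is a union of regular dodecahedra.
\end{remark}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{glue}]
Gluing preserves the class of compact right-angled polytopes. Conversely, let $P$ be a union of $k\ge 2$ cells of a tessellation.
Some wall meets the interior of $P$. It is orthogonal to every facet of $P$ that it meets, so it cuts $P$ into two right-angled
polytopes, each consisting of fewer than $k$ cells. We conclude by induction on $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{min}]
1) Let $P$ be glued from $P_1$ and $P_2$ along a facet $F$ with $m$ two-dimensional faces. Denote by $n$, $n_1$ and $n_2$ the numbers of
facets of $P$, $P_1$ and $P_2$. Then
$$n=n_1+n_2-m-2 .$$
Take a 2-face of $P_2$ which is not contained in $F$ and has a side in $F$. It has at least five sides, so two of them do not meet $F$.
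These two sides are cut out by two distinct facets of $P_2$. Neither of these facets is adjacent to $F$, since otherwise the lines of two
non-adjacent sides of the 2-face would be orthogonal. Hence $n_2\ge m+3$ and $n>n_1$. The statement follows from Corollary~\ref{glue} by induction.

2) The 120-cell has $120$ facets, $720$ two-dimensional faces, $1200$ edges and $600$ vertices. Its orbifold Euler characteristic is
$$1-\frac{120}{2}+\frac{720}{4}-\frac{1200}{8}+\frac{600}{16}=\frac{17}{2} .$$
By the Gauss--Bonnet formula, its volume is $\frac{4\pi^2}{3}\cdot\frac{17}{2}=\frac{34}{3}\pi^2$. So $k$ is the number of cells in $P$.
A row of $k$ cells glued along opposite facets realizes any given $k$.

3) The facets of $P$ lie in walls, and the reflections in all walls belong to the reflection group of one cell. The index equals $k$.
The reflection group of the cell has finite index in the simplex group $[5,3,3,4]$, which is arithmetic~\cite{Bug}.
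\end{proof}

\begin{proof}[Proof of Corollary~\ref{euler}]
By Corollary~\ref{min}, the volume of the manifold is $\frac{34}{3}\pi^2k$ for an integer $k$. By the Gauss--Bonnet formula, its Euler characteristic
$\chi$ satisfies $2\chi=17k$.
\end{proof}

\section*{Appendix}

Table~\ref{cosines} contains all estimates of $A$ and $B$ used in~(\ref{rough}) and in Lemma~\ref{apply}. In each row, the cosine of the angle is less than
the cosine of its lower bound. The values are rounded to five decimal places.

\begin{table}[!h]
\begin{center}
\caption{Values of cosines.}
\label{cosines}
\vspace{10pt}
\begin{tabular}{|c|r|r|r|}
\hline
angle & its cosine & lower bound & cosine of the bound\\
\hline
$A(0.745,0.745)$ & $0.42693$ & $64^\circ$ & $0.43837$\\
$B(0.745,0.745)$ & $-0.50031$ & $120^\circ$ & $-0.50000$\\
\hline
$A(0.056,0.574)$ & $0.13906$ & $82.0^\circ$ & $0.13917$\\
$A(0.574,0.574)$ & $0.36468$ & $68.6^\circ$ & $0.36488$\\
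$B(0.574,0.574)$ & $-0.66330$ & $131.5^\circ$ & $-0.66262$\\
\hline
$A(0.103,0.550)$ & $0.18203$ & $79.5^\circ$ & $0.18224$\\
$A(0.550,0.550)$ & $0.35484$ & $69.2^\circ$ & $0.35511$\\
$B(0.550,0.550)$ & $-0.68905$ & $133.5^\circ$ & $-0.68835$\\
\hline
$A(0.142,0.530)$ & $0.20754$ & $78.0^\circ$ & $0.20791$\\
$A(0.530,0.530)$ & $0.34641$ & $69.7^\circ$ & $0.34694$\\
$B(0.530,0.530)$ & $-0.71113$ & $135.3^\circ$ & $-0.71080$\\
\hline
$A(0.172,0.513)$ & $0.22307$ & $77.1^\circ$ & $0.22325$\\
$A(0.513,0.513)$ & $0.33906$ & $70.1^\circ$ & $0.34038$\\
$B(0.513,0.513)$ & $-0.73036$ & $136.9^\circ$ & $-0.73016$\\
\hline
$B(0.172,0.574)$ & $-0.95996$ & $163^\circ$ & $-0.95630$\\
\hline
\end{tabular}
\end{center}
\end{table}

\end{document}
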